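\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem*{lemma}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RInd}{\operatorname{RInd}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cO}{\mathcal O}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Commuting Schemes and Cocentres]{Commuting Schemes of Symmetric Pairs and the Density Theorem for Real Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract}

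\medskip

Let $\g=\kk\oplus\p$ be a complex reductive symmetric pair. We show that the algebra of $\kk$ invariant functions on the scheme of commuting pairs in $\kk\times\p$ is reduced. For pairs of group type this is a theorem of Li, Nadler and Yun, who obtained it from Betti geometric Langlands duality. The present proof covers all symmetric pairs and rests on Bott's theorem and Vogan's theory of fine $K$-types.

We deduce that Kazhdan's density theorem holds for the Hecke algebra $R(\g,K)$ of every real reductive algebraic group: an element with trace zero in all simple modules is a finite sum of commutators. We also deduce that the character scheme of the Klein bottle is reduced for every reductive group.

\section{Preliminaries and Main Theorem}

Lie algebras, algebraic groups and schemes are complex unless they carry the subscript $\R$. The coordinate ring of an affine scheme $X$ is written $\cO(X)$. A point of $X$ means a closed point, so a function vanishes at all points exactly when it is nilpotent.

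\subsection{}\label{1.1}

A symmetric pair is a reductive Lie algebra $\g$ with an automorphism $\theta$ of square $1$. Let $\kk$ and $\p$ be the $+1$ and $-1$ eigenspaces. Let $\fc$ be the closed subscheme of $\kk\times\p$ defined by the equations $[y,x]=0$. In terms of $\xi=y+x\in\g$ these read $[\xi,\theta\xi]=0$. Thus for $\kk=\mathfrak{so}(n)\subset\mathfrak{gl}(n)$ one obtains the scheme of matrices which commute with their transposes.

The pair is of group type if $\g=\mathfrak s\times\mathfrak s$ and $\theta$ exchanges the factors. Then $\fc$ is the usual commuting scheme of $\mathfrak s$. Joseph \cite{J} showed that the quotient of $\cO(\fc)^{\mathfrak s}$ by its nilradical is the algebra of Weyl group invariants on two copies of a Cartan subalgebra. Whether the nilradical is zero was a long-standing problem. It was solved for general linear algebras in \cite{GG}, \cite{Va}, for symplectic and orthogonal algebras in \cite{CN}, \cite{SXX}, and for all $\mathfrak s$ by Li, Nadler and Yun \cite{LNY}. The last proof passes through Langlands duality to the cocentre of the affine Hecke category.

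Pairs of group type correspond to complex groups viewed as real groups. Here we solve the problem for all real forms. We do not address the reducedness of $\fc$ itself, nor the scheme of commuting pairs in $\p\times\p$, which is a different generalization of the commuting scheme (see \cite{BLLT}).

\subsection{}\label{1.2}

Let $K$ be a reductive algebraic group with Lie algebra $\kk$, possibly disconnected. We assume that $K$ acts on $\g$ by automorphisms commuting with $\theta$, that this extends the adjoint action on $\kk$, and that its differential is $\ad$. Let $Z$ be the closed subscheme of $K\times\p$ defined by $kx=x$. The group $K$ acts on $Z$, by conjugation on the first factor.

Given finite dimensional $K$ modules $E,E'$, let $A(E,E')$ be the space of $K$ equivariant polynomial maps $\p\rightarrow\Hom(E,E')$. These are the morphisms of a graded additive category $A$. Equivalently $A(E,E')=\Hom(P_E,P_{E'})$, where $P_E=\cO(\p)\otimes E$ is a projective object in the category of $K$ equivariant $\cO(\p)$ modules. For pairs of group type the $A(E,E)$ are the classical family algebras of Kirillov \cite{Ki}.

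The cocentre $C(A)$ is the quotient of $\bigoplus_EA(E,E)$ by the span of all $bc-cb$, with $b\in A(E',E)$, $c\in A(E,E')$. An endomorphism of a direct sum has the same class as the sum of its diagonal blocks. The class of $a\in A(E,E)$ is zero if and only if $a\oplus0$ is a sum of commutators in $A(E\oplus F,E\oplus F)$ for some $F$.

\subsection{}\label{1.3}

Let $G_\R$ be the group of real points of a connected reductive group $G$ defined over $\R$. Let $\theta$ be a Cartan involution and $K=G^\theta$. Let $\mathscr R=R(\g,K)$ be the Hecke algebra \cite[Chap.\ I]{KV}. It is the convolution algebra of $K_\R$ finite distributions on $G_\R$ with support in the maximal compact subgroup $K_\R$. Its non-degenerate modules are the $(\g,K)$ modules, and each element of $\mathscr R$ acts on an admissible module by an operator of finite rank.

Set $\widetilde P_E=U(\g)\otimes_{U(\kk)}E$ and $H(E,E')=\Hom_{\g,K}(\widetilde P_E,\widetilde P_{E'})$. Frobenius reciprocity gives
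$$\Hom_{\g,K}(\widetilde P_E,X)=\Hom_K(E,X).$$
So $a\in H(E,E)$ acts on the right hand side. When $X$ is admissible we denote its trace by $\Theta_X(a)$. The canonical filtration of $U(\g)$ filters the category $H$. Its associated graded category is $A$, once $S(\p)$ is identified with $\cO(\p)$ through an invariant form $(\ ,\ )$.

Let $e\in\mathscr R$ be the projector onto a finite set of $K$-types. Then $\mathscr Re$ is some $\widetilde P_E$, and $e\mathscr Re$ is opposite to $H(E,E)$. Every $\widetilde P_F$ is a direct summand of a multiple of some $\mathscr Re$. Hence $\mathscr R/[\mathscr R,\mathscr R]$ identifies with the cocentre $C(H)$, and the character of $X$ identifies with $\Theta_X$.

\subsection{}\label{1.4}

For a reductive $p$-adic group, Kazhdan \cite[Thm.\ 0]{Ka} proved that an element of the Hecke algebra annihilated by all irreducible characters is a sum of commutators. This is the density theorem. Its proof goes through orbital integrals.

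For real groups, Clozel and Delorme \cite{CD} described the \emph{image} of the trace map on $K$ finite test functions. The density problem for $\mathscr R$ concerns the \emph{kernel} of the trace map. We know of no earlier solution for general $G_\R$. It turns out that this problem and that of \ref{1.1} can be solved together.

\subsection{}\label{1.5}

Our main result is the following.

\begin{thm}
\

(i) For every symmetric pair, $\cO(\fc)^\kk$ is reduced. Thus a $\kk$ invariant polynomial on $\g$ which vanishes on all $\theta$ stable Cartan subalgebras lies in the ideal generated by the coordinates of $[\xi,\theta\xi]$.

\smallskip

(ii) For every $K$ as in \ref{1.2}, $\cO(Z)^K$ is reduced.

\smallskip

(iii) Let $G_\R$ be as in \ref{1.3}. An element of $\mathscr R$ which has trace zero in every simple $(\g,K)$ module is a finite sum of commutators. Moreover $\operatorname{gr}(\mathscr R/[\mathscr R,\mathscr R])\cong\cO(Z)^K$.
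\end{thm}

\subsection{}\label{1.6}

In Section 2 we identify $\cO(Z)^K$ with $C(A)$. In Section 3 we filter $A$ by the size of $K$-types and show that each layer comes from a Levi subgroup. In Section 4 we show that the layers are products of skew group algebras of smooth varieties. Section 5 proves the theorem. Section 6 describes the cocentre and treats the Klein bottle.

Several of the ideas have earlier sources. The passage to a quasi-split Levi subgroup is a commutative version of Vogan's theory of lowest $K$-types \cite{V1}, \cite{V2}. The corresponding homomorphisms for $U(\g)^K$ were studied by Delorme \cite{D}. Higson \cite{H} and Afgoustidis \cite{Af} used lowest $K$-types to compare $G_\R$ with its Cartan motion group. The use of a zonotope and Koszul complexes in Section 3 follows \v Spenko and Van den Bergh \cite{SB}. Cocentres were computed one layer at a time by Elias and Lauda \cite{EL} for cellular categories, and a categorical decomposition of a cocentre is central to \cite{LNY}.

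\section{The Cocentre as an Algebra of Invariants}

In this section $K$ is as in \ref{1.2}.

\subsection{}\label{2.1}

For $a\in A(E,E)$ define $f_a\in\cO(K\times\p)^K$ by
$$f_a(k,x)=\tr_E(k\,a(x)).$$
The following is a standard description of zeroth Hochschild homology. We give the proof because the scheme structure matters.

\begin{lemma}
The map $a\mapsto f_a|_Z$ induces an isomorphism of $C(A)$ onto $\cO(Z)^K$.
\end{lemma}

\begin{proof}
Let $I$ be the ideal defining $Z$. Since $K$ is reductive, $\cO(Z)^K=\cO(K\times\p)^K/I^K$. Equivariance gives $k\,b(x)=b(kx)\,k$. Hence
$$f_{bc}(k,x)-f_{cb}(k,x)=\tr\bigl((b(kx)-b(x))\,k\,c(x)\bigr),$$
which lies in $I$. So the map is well defined.

Let $D$ be the direct sum of the $A(E,E)$ over the isomorphism classes of simple modules. By the Peter-Weyl theorem, $a\mapsto f_a$ is a bijection of $D$ onto $\cO(K\times\p)^K$. This gives surjectivity. Moreover every endomorphism $a$ has the same class, and the same function $f_a$, as the element of $D$ formed from its diagonal blocks. So the class of $a$ depends only on $f_a\in\cO(K\times\p)$. It remains to write each element of $I^K$ as a sum of terms $f_{bc}-f_{cb}$.

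By averaging, such an element takes the form $\langle g(k,x),x-kx\rangle$, where $g:K\times\p\rightarrow\p^*$ is equivariant. By the Peter-Weyl theorem again, $g$ is a sum of maps given by
$$\langle g(k,x),x'\rangle=\tr_E\bigl(k\,b(x)(\,\cdot\otimes x')\bigr),\qquad b\in A(E\otimes\p,E).$$
Define $c\in A(E,E\otimes\p)$ by $c(x)v=v\otimes x$. Then $f_{bc}=\langle g,x\rangle$ and $f_{cb}=\langle g,kx\rangle$.
\end{proof}

\subsection{}\label{2.2}

\begin{lemma}
\

(i) If $f\in\cO(Z)^K$ vanishes at all points $(k,x)$ with $x$ semisimple, then it vanishes at all points.

\smallskip

(ii) If $f\in\cO(\fc)^\kk$ vanishes on all $\theta$ stable Cartan subalgebras, then it vanishes at all points.
\end{lemma}

\begin{proof}
Take $(k,x)\in Z$, with Jordan decompositions $k=k_s\exp y_n$ and $x=x_s+x_n$. The centralizer $\fz$ of $k_s$ and $x_s$ in $\g$ is reductive and $\theta$ stable. The elements $y_n\in\kk$ and $x_n\in\p$ commute, and span a $\theta$ stable subalgebra of nilpotent elements of $\fz$.

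Such a subalgebra lies in the nilradical of a parabolic subalgebra of $\fz$ canonically attached to it (Morozov, Borel-Tits). This parabolic is $\theta$ stable, so it contains a $\theta$ stable Cartan subalgebra. The sum $h$ of the coroots of the roots in its nilradical lies in $\kk\cap\fz$ and has positive eigenvalues on the nilradical. Applying $\exp(-th)$ with $t\rightarrow+\infty$ gives $f(k,x)=f(k_s,x_s)$. Hence (i).

In the same way $f(y,x)=f(y_s,x_s)$ in (ii). Any $\theta$ stable Cartan subalgebra of the centralizer of $y_s$ and $x_s$ contains both elements and is a Cartan subalgebra of $\g$. Hence (ii).
\end{proof}

\section{Reduction to Levi Subgroups}

In Sections 3 and 4, $G^0_\R$ is the identity component of a group as in \ref{1.3}, and $K$ is the complexification of its maximal compact subgroup. Thus $K$ is connected. We call this the connected case.

\subsection{}\label{3.1}

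Fix a maximal torus $T$ of $K$, with Lie algebra $\ft$, and a system of positive roots of $K$, with half sum $\rho_c$. We use $(\ ,\ )$ to identify $\ft$ with $\ft^*$, and take it to be positive definite on the real span $V$ of the weights of $T$.

Let $\beta$ run over the weights of $T$ in $\p$, repeated according to multiplicity. The non-zero ones occur in opposite pairs. Set
$$\Sigma=\Bigl\{\sum_\beta c_\beta\beta\ \Big|\ 0\leq c_\beta\leq\tfrac12\Bigr\},\qquad h_\p(\lambda)=\tfrac12\sum_{(\beta,\lambda)>0}(\beta,\lambda).$$
The polytope $\Sigma$ is stable under the Weyl group of $K$. The maximum of $(\,\cdot\,,\lambda)$ on $\Sigma$ is $h_\p(\lambda)$. Let $\Sigma^\lambda$ be the face on which it is attained.

For $\eta\in V$, let $d(\eta)$ be $\eta$ minus the nearest point of $\Sigma$. By convexity,
$$d(\eta)=\lambda\quad\Longleftrightarrow\quad\eta-\lambda\in\Sigma^\lambda.\eqno{(*)}$$
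If $E$ is simple with highest weight $\mu$, set $\lambda_E=d(\mu+\rho_c)$. Only finitely many $E$ have $|\lambda_E|$ below a given bound. Let $\mathscr W_\lambda$ be the set of simple modules $E$ with $\lambda_E=\lambda$.

\subsection{}\label{3.2}

Fix $\lambda$ such that $\mathscr W_\lambda$ is non-empty. Call $(\nu,\lambda)$ the level of the weight $\nu$. This grades every $K$ module, and we write $\p_{>0}$, $\kk_{\leq0}$, and so on, for the corresponding sums of graded pieces.

The centralizer of $\lambda$ in $G^0_\R$ is again a group in the connected case. Its symmetric pair $\g_\lambda=\kk_\lambda\oplus\p_\lambda$ is the part of $\g$ of level zero. We denote the objects attached to it by $K_\lambda$, $A_\lambda$, $Z_\lambda$, $\Sigma_\lambda$, $\rho_{c,\lambda}$. Write $\rho(N)$ for the half sum of the weights of a $T$ module $N$. Then
$$\Sigma^\lambda=\rho(\p_{>0})+\Sigma_\lambda.\eqno{(*)}$$
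Set $m=|\lambda|^2+h_\p(\lambda)-(\rho_c,\lambda)$.

\begin{lemma}
\

(i) $\lambda$ is dominant. A weight $\mu$ which is dominant for $K_\lambda$ and satisfies $d(\mu+\rho_c)=\lambda$ is dominant for $K$.

\smallskip

(ii) Let $F$ be simple with $|\lambda_F|\leq|\lambda|$. Then all levels of $F$ are at most $m$, and $m$ occurs if and only if $F\in\mathscr W_\lambda$.

\smallskip

(iii) If $d(\eta)=\lambda$ and $\gamma$ is a weight of $\Lambda^s\p_{>0}$ with $s\geq1$, then $|d(\eta-\gamma)|<|\lambda|$.
\end{lemma}

\begin{proof}
Take $\sigma\in\Sigma^\lambda$ and a root $\alpha$ of $K$. Since $s_\alpha\sigma\in\Sigma$, one has $(s_\alpha\sigma,\lambda)\leq(\sigma,\lambda)$. This says that $(\sigma,\alpha)(\lambda,\alpha)\geq0$. So if $(\lambda,\alpha)\neq0$, then $(\lambda+\sigma,\alpha)$ is non-zero and has the sign of $(\lambda,\alpha)$. Taking $\lambda+\sigma=\mu+\rho_c$ gives both parts of (i).

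Let $\mu$ be the highest weight of $F$, and write $\mu+\rho_c=\lambda_F+\sigma$ with $\sigma\in\Sigma$. The top level of $F$ is
$$(\mu,\lambda)=(\lambda_F,\lambda)+(\sigma,\lambda)-(\rho_c,\lambda)\leq m.$$
Equality forces $(\lambda_F,\lambda)=|\lambda|^2$, and so $\lambda_F=\lambda$. The converse follows from \ref{3.1}$(*)$. Hence (ii).

For (iii), write $\eta=\lambda+\sigma$. By $(*)$ we may take the coefficients of $\sigma$ to be $c_\beta=\frac12$, $c_{-\beta}=0$, for each $\beta$ of positive level. Subtracting $\beta$ amounts to exchanging these two coefficients. Thus $\sigma-\gamma\in\Sigma$, and so $|d(\eta-\gamma)|\leq|\lambda|$. If equality held, $\sigma-\gamma$ would be the nearest point, and so would lie in $\Sigma^\lambda$. This is impossible since $(\gamma,\lambda)>0$.
\end{proof}

\subsection{}\label{3.3}

For $E\in\mathscr W_\lambda$, let $E^\lambda$ be its subspace of level $m$. It is the simple $K_\lambda$ module with the same highest weight as $E$. If $a\in A(E',E)$ and $x\in\p_\lambda$, then $a(x)$ preserves levels. So for $E,E'\in\mathscr W_\lambda$, restriction gives a map
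$$\pi_\lambda:A(E',E)\longrightarrow A_\lambda(E'^\lambda,E^\lambda),$$
which respects composition. Call a $K$ module lower if $|\lambda_F|<|\lambda|$ for each of its simple constituents $F$.

\begin{prop}
The map $\pi_\lambda$ is surjective. Every element of its kernel factors in $A$ through a lower module.
\end{prop}

\begin{proof}
Let $Q\subset K$ be the parabolic subgroup with Lie algebra $\kk_{\leq0}$. It contains the negative Borel subgroup $B$. We view $E^\lambda$ as a quotient $Q$ module of $E$. In the derived category of $K$ equivariant $\cO(\p)$ modules, set
$$\Delta=\RInd_Q^K\bigl(\cO(\p_{\leq0})\otimes E^\lambda\bigr).$$
By Bott's theorem $P_E=\RInd_Q^K(\cO(\p)\otimes E^\lambda)$. So restriction to $\p_{\leq0}$ gives a morphism $P_E\rightarrow\Delta$. Complete it to a distinguished triangle $N\rightarrow P_E\rightarrow\Delta\rightarrow N[1]$.

First we compute morphisms into $\Delta$. Let $F$ be simple with $|\lambda_F|\leq|\lambda|$. By Frobenius reciprocity, $\Hom(P_F,\Delta[i])$ is the $i$-th cohomology group of the complex
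$$\bigl(\Lambda^\bullet(\kk_{<0})^*\otimes\Hom(F,E^\lambda)\otimes\cO(\p_{\leq0})\bigr)^{K_\lambda}.$$
All three factors have non-negative levels, the second by Lemma \ref{3.2}(ii). An invariant has level zero. Therefore
$$\Hom(P_F,\Delta[i])=\begin{cases}A_\lambda(F^\lambda,E^\lambda)&\text{if } i=0 \text{ and } F\in\mathscr W_\lambda,\\0&\text{otherwise.}\end{cases}\eqno{(*)}$$
In the first case the map $\Hom(P_F,P_E)\rightarrow\Hom(P_F,\Delta)$ is $\pi_\lambda$.

Next we describe $N$. The Koszul resolution of $\cO(\p_{\leq0})$ has terms $\cO(\p)\otimes L_s$, where $L_s=\Lambda^s(\p/\p_{\leq0})^*$. So $N$ is an iterated extension of shifts of the objects
$$\cO(\p)\otimes\RInd_Q^K(E^\lambda\otimes L_s)=\cO(\p)\otimes\RInd_B^K(\mathbb C_\mu\otimes L_s),\qquad s\geq1,$$
where $\mu$ is the highest weight of $E$. Let $\mu'$ be the highest weight of a constituent of the cohomology of $\RInd_B^K(\mathbb C_\mu\otimes L_s)$. By Bott's theorem, $\mu'+\rho_c$ is conjugate under the Weyl group to $\mu+\rho_c-\gamma$, for some weight $\gamma$ of $\Lambda^s\p_{>0}$. By Lemma \ref{3.2}(iii) this constituent is lower. Since the $P_F$ are projective, $N$ is represented by a bounded complex $N^\bullet$ whose terms are direct summands of modules $P_F$ with $F$ lower.

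We claim that one can take $N^j=0$ for $j>0$. For $F$ lower and $j>0$, $(*)$ gives $\Hom(P_F,N[j])=\Hom(P_F,P_E[j])=0$. Suppose that the last non-zero term is $N^j$, with $j>0$. Its identity map is a cocycle in $\Hom(N^j,N^\bullet)$, hence a coboundary. So $N^{j-1}\rightarrow N^j$ is a split surjection, and we may cancel $N^j$. Repeating this proves the claim.

It follows that $\Hom(P_{E'},N[1])=0$. We obtain an exact sequence
$$\Hom(P_{E'},N)\longrightarrow A(E',E)\stackrel{\pi_\lambda}{\longrightarrow}A_\lambda(E'^\lambda,E^\lambda)\longrightarrow0.$$
Every morphism in the image of the first arrow factors through $N^0$, and so through some $P_F$ with $F$ lower.
\end{proof}

\subsection{}\label{3.4}

Call $\zeta\in V$ central for $\g$ if it is orthogonal to all weights of $T$ in $\g$. For such $\zeta$, let $\mathscr F(K,\zeta)$ be the set of simple $K$ modules whose highest weight $\mu$ satisfies $\mu+\rho_c\in\zeta+\Sigma$.

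\begin{lemma}
The element $\zeta=\lambda-\rho(\g_{>0})$ is central for $\g_\lambda$. The map $E\mapsto E^\lambda\otimes(\det\p_{>0})^{-1}$ is a bijection of $\mathscr W_\lambda$ onto $\mathscr F(K_\lambda,\zeta)$.
\end{lemma}

\begin{proof}
The first assertion holds because $2\rho(\g_{>0})$ is the restriction to $\ft$ of a character of $\g_\lambda$. Set $\mu'=\mu-2\rho(\p_{>0})$, and note that $\rho_c=\rho_{c,\lambda}+\rho(\kk_{>0})$. By \ref{3.1}$(*)$ and \ref{3.2}$(*)$, the condition $d(\mu+\rho_c)=\lambda$ is equivalent to $\mu'+\rho_{c,\lambda}\in\zeta+\Sigma_\lambda$. So the map is well defined and injective. It is surjective by Lemma \ref{3.2}(i).
\end{proof}

\section{Fine $K$-Types and Skew Group Algebras}

The results of this section will be applied to the groups $K_\lambda$. We drop the subscript.

\subsection{}\label{4.1}

Let $\fa\subset\p$ be the complexification of a maximal abelian subspace of $\p_\R$. Let $M$ and $M'$ be its centralizer and normalizer in $K$, and set $W=M'/M$.

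Suppose that $G^0_\R$ is quasi-split. Then $M$ is abelian. Each indivisible restricted root $\alpha$ defines a simple subalgebra of $\g_\R$ of real rank one, which is $\mathfrak{sl}(2,\R)$, $\mathfrak{sl}(2,\mathbb C)$ or $\mathfrak{su}(2,1)$. Call $\alpha$ real in the first case and complex in the other two. Let $\kk_\alpha\oplus\p_\alpha$ be the complexification of this subalgebra, and let $K_\alpha\subset K$ be the connected subgroup with Lie algebra $\kk_\alpha$. It contains a representative $n_\alpha$ of the reflection $s_\alpha\in W$.

If $\alpha$ is real, then $K_\alpha$ is the image of $SO(2)\subset SL(2)$. We label its weights by integers, those on $\p_\alpha$ being $\pm2$. We choose $n_\alpha$ to act by $i^j$ in weight $j$. Then $m_\alpha=n_\alpha^2$ lies in $M$.

A simple $K$ module is called fine if $K_\alpha$ acts trivially for each complex $\alpha$, and has only the weights $0,\pm1$ for each real $\alpha$. Let $\delta$ be a character of $M$ occurring in a fine module, and let $W_\delta$ be its stabilizer in $W$. Let $W^0_\delta$ be the subgroup generated by the $s_\alpha$ for which $\alpha$ is complex, or is real with $\delta(m_\alpha)=1$.

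We use the following results of Vogan. For (i) see \cite[Sect.\ 5.3]{V2} and \cite[Sect.\ 2]{SV}. For (ii) and (iii) see \cite[Sect.\ 4.3]{V2}, in particular Theorem 4.3.16.

\begin{thm}[Vogan]
Let $\zeta$ be central and suppose that $\mathscr F(K,\zeta)$ is non-empty.

\smallskip

(i) $G^0_\R$ is quasi-split, and $\mathscr F(K,\zeta)$ consists of all fine modules on which the intersection of $\kk$ with the centre of $\g$ acts by $\zeta$.

\smallskip

(ii) The restriction of a fine module to $M$ is multiplicity free.

\smallskip

(iii) For $\delta$ as above, $W^0_\delta$ is normal in $W_\delta$ and $R_\delta=W_\delta/W^0_\delta$ is abelian. Exactly $|R_\delta|$ fine modules contain $\delta$.
\end{thm}

\textbf{Remark.} In these references the hypothesis of (i) is that Vogan's parameter of the highest weight $\mu$ equals $\zeta$. Let us check that this agrees with \ref{3.4}. Choose a positive system of roots of $(\g,\ft)$ making $\mu+2\rho_c$ dominant, with half sum $\rho$. The parameter is the projection of $\mu+2\rho_c-\rho$ onto the closed positive chamber (\cite{C}, \cite{SV}). It equals $\zeta$ exactly when $\rho-(\mu+2\rho_c-\zeta)$ is a non-negative combination of positive roots. This means that $\mu+2\rho_c-\zeta$ lies in the convex hull of the conjugates of $\rho$ under the Weyl group of $(\g,\ft)$.

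This hull has support function $h_\kk+h_\p$, where $h_\kk$ is defined like $h_\p$. Membership of a $K$ dominant element in this hull, or in $\Sigma$, may be tested on $K$ dominant $\xi$. For these $h_\kk(\xi)=(\rho_c,\xi)$. So the condition is equivalent to $\mu+\rho_c-\zeta\in\Sigma$.

\subsection{}\label{4.2}

The next lemma is an analogue of Broer's restriction theorem for small modules \cite{Br}.

\begin{lemma}
Let $E,E'$ be fine. Restriction to $\fa$ is an isomorphism of $A(E,E')$ onto $(\Hom_M(E,E')\otimes\cO(\fa))^W$.
\end{lemma}

\begin{proof}
The set of regular semisimple elements of $\p$ is open and dense, and is isomorphic to $K\times^{M'}\fa_{\rm reg}$. So restriction is injective. Moreover each element $b$ of the target extends to an equivariant rational map on $\p$, which is regular on this open set.

Suppose that the polar divisor of $b$ is non-empty. It is closed and $K$ stable. The quotient map $\p\rightarrow\fa/W$ is equidimensional, and the closed orbits are those which meet $\fa$ \cite{KR}. So the image of the divisor is a hypersurface contained in the discriminant. Hence the divisor contains a point $x_0\in\fa$ lying on exactly one root hyperplane $\ker\alpha$.

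The centralizer of $x_0$ in $\p$ is $\p'=\ker\alpha\oplus\p_\alpha$, and the action map $K\times\p'\rightarrow\p$ is smooth at $(1,x_0)$. So we obtain a contradiction if we show that $b|_{\p'}$ is polynomial. We suppress the variables in $\ker\alpha$, which are fixed by $K_\alpha$.

Suppose that $\alpha$ is complex. Then $K_\alpha$ acts trivially on $\Hom(E,E')$. So $b$ is even on the line $\fa\cap\p_\alpha$, and on $\p_\alpha$ it is a polynomial in the invariant quadratic form.

Suppose that $\alpha$ is real. Let $z_\pm$ be coordinates on the weight spaces of $\p_\alpha$ of weight $\pm2$, chosen so that $z_+=z_-=:z$ on $\fa\cap\p_\alpha$. The weights of $K_\alpha$ on $\Hom(E,E')$ lie between $-2$ and $2$. Since $m_\alpha$ fixes $b|_\fa$, only the weights $0,\pm2$ occur in it. By equivariance under $n_\alpha$, its components have the form $b_0(z^2)$ and $zb_\pm(z^2)$, with $b_0,b_\pm$ polynomial. Hence on $\p_\alpha$ one has
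$$b=b_0(z_+z_-)+z_+b_+(z_+z_-)+z_-b_-(z_+z_-),$$
which is polynomial.
\end{proof}

\subsection{}\label{4.3}

Let $\zeta$ be as in Theorem \ref{4.1}, and let $E$ be the direct sum of the members of $\mathscr F(K,\zeta)$. For $\delta$ occurring in $E$, set $Y_\delta=\fa/W^0_\delta$. By Chevalley's theorem this is a smooth variety, and $R_\delta$ acts on it.

\begin{prop}
\

(i) $A(E,E)$ is isomorphic to the product of the skew group algebras $\cO(Y_\delta)\rtimes R_\delta$, taken over the $W$ orbits of the characters $\delta$ occurring in $E$.

\smallskip

(ii) If $a\in A(E,E)$ and $f_a$ vanishes at all points of $Z$, then $a$ is a sum of commutators in $A(E,E)$.
\end{prop}

\begin{proof}
Let $E_\delta$ be the $\delta$ eigenspace of $M$ in $E$. By Lemma \ref{4.2}, $A(E,E)$ is the product over the orbits of the algebras
$$B_\delta=(\End E_\delta\otimes\cO(\fa))^{W_\delta}.$$
Fix $\delta$, and write $R=R_\delta$, $Y=Y_\delta$. Let $M'_\delta$ be the inverse image of $W_\delta$ in $M'$.

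By Theorem \ref{4.1}, every fine module containing $\delta$ occurs in $E$. So $E_\delta$ is a direct sum of $|R|$ lines, one in each such module. On each line $M'_\delta$ acts by a character extending $\delta$. If $s_\alpha$ is one of the generators of $W^0_\delta$, then $K_\alpha$ acts trivially on $E_\delta$. For real $\alpha$ this is because $\delta(m_\alpha)=1$ excludes the weights $\pm1$. So on dividing the characters of the lines by one of them, we obtain characters of $R$.

These are pairwise distinct. Otherwise Lemma \ref{4.2} would give a non-zero morphism of degree zero between two non-isomorphic simple $K$ modules. Since there are $|R|$ of them, they are all the characters $\chi$ of $R$. Thus $B_\delta$ is the algebra of matrices $(a_{\chi\chi'})$, where $a_{\chi\chi'}\in\cO(Y)$ satisfies $a_{\chi\chi'}(ry)=\chi(r)\chi'(r)^{-1}a_{\chi\chi'}(y)$. This is the decomposition of $\cO(Y)\rtimes R$ with respect to the idempotents $e_\chi=|R|^{-1}\sum_r\chi(r)r$. Hence (i).

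Now take $a$ as in (ii). Modulo commutators with the $e_\chi$, its component in $B_\delta$ equals
$$\sum_\chi a_{\chi\chi}e_\chi=\sum_{r\in R}c_r\,r,\qquad\text{where } c_r=|R|^{-1}\sum_\chi\chi(r)a_{\chi\chi}.$$
Let $y\in Y$ be fixed by $r$. Choose $x\in\fa$ above $y$, and $n\in M'_\delta$ above $r$ such that $nx=x$. Then $(un,x)\in Z$ for all $u\in M$, so $f_a(un,x)=0$. Averaging over $u\in M_\R$ against $\delta^{-1}$ shows that $n\,a(x)$ has trace zero on $E_\delta$. This says that $c_r(y)=0$.

The fixed point subscheme $Y^r$ is smooth, since $Y$ is smooth and $r$ has finite order. So $c_r$ lies in its defining ideal, which is generated by the functions $g-r(g)$, for $g\in\cO(Y)$. Finally $g'(g-r(g))\,r=[g,g'r]$ for all $g'\in\cO(Y)$. Hence (ii).
\end{proof}

\textbf{Remark.} Tensoring $E$ by a character of $K$ does not change $A(E,E)$, and it multiplies $f_a$ by this character. So the proposition also holds after such a twist.

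\section{Proof of Main Theorem}

\subsection{}\label{5.1}

We first prove (ii) of Theorem \ref{1.5} in the connected case. By Lemma \ref{2.1} we must show that if $f_a$ vanishes at all points of $Z$, then the class of $a$ in $C(A)$ is zero.

List the $\lambda$ with $\mathscr W_\lambda$ non-empty as $\lambda_1,\lambda_2,\ldots$, in order of non-decreasing norm. Let $E_i$ be the direct sum of the members of $\mathscr W_{\lambda_i}$. Let $C_n\subset C(A)$ be the sum of the images of the $A(E_i,E_i)$, for $i\leq n$. Then $C_0=0$, and the $C_n$ exhaust $C(A)$.

Suppose that the class of $a$ is that of $a_1+\cdots+a_n$, with $a_i\in A(E_i,E_i)$. Set $\lambda=\lambda_n$, and take a point $(k,x)$ of $Z_\lambda$. Then $(\exp(t\lambda)k,x)\in Z$ for all $t\in\mathbb C$, so
$$\sum_{i\leq n}f_{a_i}(\exp(t\lambda)k,x)=0.$$
The left hand side is a linear combination of the functions $e^{tl}$, where $l$ runs over the levels of the $E_i$. By Lemma \ref{3.2}(ii), level $m$ occurs only in $E_n$. So the coefficient of $e^{tm}$ is $f_{\pi_\lambda(a_n)}(k,x)$, which must therefore vanish.

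By Lemma \ref{3.4}, Proposition \ref{4.3}(ii) and Remark \ref{4.3}, $\pi_\lambda(a_n)$ is a sum of commutators. By Proposition \ref{3.3} these lift to commutators in $A(E_n,E_n)$. After subtracting the lifts, $a_n$ lies in the kernel of $\pi_\lambda$, so it factors as $bc$ through a lower module $F$. The class of $bc$ is that of $cb\in A(F,F)$, which lies in $C_{n-1}$. By induction on $n$, the class of $a$ is zero.

\subsection{}\label{5.2}

Consider (i). The centre of $\g$ only contributes a polynomial factor to $\cO(\fc)^\kk$, so we may assume $\g$ semisimple. The pair then comes from a connected adjoint real group, to which \ref{5.1} applies.

One has $e^{\ad y}x-x=u(y)[y,x]$, where $u(y)$ is an invertible formal power series in $\ad y$. So $(y,x)\mapsto(\exp y,x)$ identifies the formal neighbourhood of $0$ in $\fc$ with that of $z=(1,0)$ in $Z$. This identification is $K$ equivariant.

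Since $z$ is a fixed point, the invariants in the completed local ring of $Z$ at $z$ form the completion of $\cO(Z)^K$ at the corresponding maximal ideal. (To see this, embed $Z$ in a $K$ module with $z$ as origin and use the grading of its ring of invariants.) A completed local ring of a reduced algebra of finite type is reduced. So the invariants in the completion of $\cO(\fc)$ at $0$ form a reduced algebra. The graded algebra $\cO(\fc)^\kk$ embeds in it, and so is reduced. The second assertion of (i) now follows from Lemma \ref{2.2}(ii).

\subsection{}\label{5.3}

The following lemma transfers (i) to other schemes. An infinitesimal point of $X$ at $z$ means a point with values in a finite dimensional local algebra $(S,\mathfrak m)$ which reduces to $z$ modulo $\mathfrak m$.

\begin{lemma}
Let an algebraic group $\Gamma$ act on an affine scheme $X$ of finite type, and take $z\in X$. Let $\kk'\oplus\p'$ be a symmetric pair with $\kk'\subset\operatorname{Lie}\Gamma$, and let $\fc'$ be its commuting scheme. Let $\iota$ be a $\kk'$ equivariant morphism from the formal neighbourhood of $0$ in $\fc'$ to $X$. Suppose that every infinitesimal point of $X$ at $z$ is conjugate under $\Gamma(S)$ to one in the image of $\iota$. Then every nilpotent $f\in\cO(X)^\Gamma$ is zero in a neighbourhood of $z$.
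\end{lemma}

\begin{proof}
The formal function $\iota^*f$ is invariant and nilpotent. If it were non-zero, its lowest homogeneous term would contradict (i). So $f$ vanishes on all infinitesimal points at $z$. By Krull's intersection theorem it is zero in the local ring at $z$.
\end{proof}

Now let $K$ be arbitrary, and suppose that $f\in\cO(Z)^K$ is nilpotent and non-zero. We may take $f$ homogeneous in $x$. The support of the module $\cO(Z)f$ is closed, non-empty, and stable under $K$ and under dilations of $\p$. So it contains a point $z=(s,0)$ with $s$ semisimple.

The fixed subalgebra $\g^s=\kk^s\oplus\p^s$ is a symmetric pair. Set $\iota(y,x)=(s\exp y,x)$. Since $\kk=\kk^s\oplus(s-1)\kk$, every infinitesimal point of $Z$ at $z$ is conjugate to some $(s\exp y,x)$, with $y\in\kk^s\otimes\mathfrak m$ and $x\in\p\otimes\mathfrak m$. The operator $se^{\ad y}-1$ is invertible on $(s-1)\p\otimes S$. So the equation $se^{\ad y}x=x$ forces $x\in\p^s\otimes\mathfrak m$, and then $[y,x]=0$. By the lemma $f$ is zero near $z$, which is a contradiction. This proves (ii).

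\subsection{}\label{5.4}

It remains to prove (iii). Adopt the notation of \ref{1.3}.

We need one more result of Vogan \cite{V3}. For a group as in \ref{1.3}, each simple $K$ module $\sigma$ is the unique lowest $K$-type of some simple $(\g,K)$ module $X_\sigma$. Thus $\sigma$ occurs in $X_\sigma$, and every other $K$-type of $X_\sigma$ has strictly larger norm in the sense of Vogan. Let $(c_\sigma)$ be a finitely supported family of complex numbers. Considering a $\sigma$ of largest norm in its support, we obtain
$$\sum_\sigma c_\sigma\dim\Hom_K(\sigma,X)=0\ \text{ for all simple } X\quad\Longrightarrow\quad c_\sigma=0\ \text{ for all }\sigma.\eqno{(*)}$$

\begin{lemma}
Let $a\in H(E,E)$ have degree at most $n$, and let $\bar a\in A(E,E)$ be its symbol of degree $n$. If $\Theta_X(a)=0$ for all simple $X$, then $f_{\bar a}$ vanishes at all points of $Z$.
\end{lemma}

\begin{proof}
By Lemma \ref{2.2}(i) it suffices to consider points $(k,x_0)$ with $x_0\in\fa$, where $\fa$ is as in \ref{4.1}. Let $\fa'\subset\fa$ be the common kernel of the restricted roots which vanish at $x_0$. The centralizer $L$ of $x_0$ in $G$ is connected and equals the centralizer of $\fa'$. It is a Levi factor of a parabolic subgroup defined over $\R$, and $k$ lies in $K_L=L^\theta$. By Zariski density it is enough to show that $f_{\bar a}(k,x)=0$, for all $k\in K_L$ and $x\in\fa'_\R$.

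Fix such an $x$ and a simple $(\mathfrak l,K_L)$ module $X'$. For $t\in\mathbb C$, twist $X'$ by the character of $L_\R$ which has differential $t(x,\,\cdot\,)$ and is trivial on the maximal compact subgroup. Let $X_t$ be the parabolically induced module. It has finite length, so $\Theta_{X_t}(a)=0$.

Realize all the $X_t$ on the same space of $X'$ valued functions on $K_\R$. The action of $\xi\in\g$ is then affine in $t$, and the coefficient of $t$ is multiplication by the function $k\mapsto(x,k\xi)$. By Frobenius reciprocity, evaluation at the identity identifies $\Hom_K(E,X_t)$ with $\Hom_{K_L}(E,X')$. On this space $a$ acts by a polynomial in $t$ of degree at most $n$. The coefficient of $t^n$ is $\varphi\mapsto\varphi\circ\bar a(x)$.

For each simple $K_L$ module $\sigma$, let $c_\sigma$ be the trace of $\bar a(x)$ on $\Hom_{K_L}(\sigma,E)$. The coefficient of $t^n$ in $\Theta_{X_t}(a)$ is then $\sum_\sigma c_\sigma\dim\Hom_{K_L}(\sigma,X')$. This is zero for every $X'$. So all $c_\sigma$ vanish, by $(*)$ applied to $L_\R$. Hence $f_{\bar a}(k,x)=\sum_\sigma c_\sigma\tr_\sigma(k)=0$.
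\end{proof}

Take $a$ as in the lemma. By (ii) and Lemma \ref{2.1}, the class of $\bar a$ in $C(A)$ is zero. So after enlarging $E$ we can write $\bar a=\sum_i[\bar b_i,\bar c_i]$, where $\bar b_i,\bar c_i$ are homogeneous with degrees adding up to $n$. Lift them to $b_i,c_i\in H(E,E)$. Then $a-\sum_i[b_i,c_i]$ has degree less than $n$, and all its traces are zero. By induction on $n$, the class of $a$ in $C(H)$ is zero. This is the first assertion of (iii).

Finally, lifting symbols gives a surjection $C(A)\rightarrow\operatorname{gr}C(H)$. Suppose that $a$ has degree $n$ and has the same class in $C(H)$ as an element $a'$ of smaller degree. All traces of $a\oplus(-a')$ are zero, and its symbol is $\bar a\oplus0$. So the class of $\bar a$ is zero, as above. Hence the surjection is injective, and Lemma \ref{2.1} completes the proof of Theorem \ref{1.5}.

\section{Two Further Consequences}

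\subsection{}\label{6.1}

In the connected case the proof also determines the cocentre. Recall the filtration $(C_n)$ of $C(A)\cong\cO(Z)^K$ defined in \ref{5.1}.

\begin{cor}
One has
$$C_n/C_{n-1}\cong\bigoplus_\delta\ \bigoplus_{r\in R_\delta}\cO(Y_\delta^r)^{R_\delta},$$
where $\delta$, $R_\delta$, $Y_\delta$ are the data attached by Lemma \ref{3.4} and Proposition \ref{4.3}(i) to $K_{\lambda_n}$.
\end{cor}

\begin{proof}
Set $\lambda=\lambda_n$. By Proposition \ref{3.3}, lifting through $\pi_\lambda$ gives a well defined surjection from the cocentre of the algebra $A_\lambda(E_n^\lambda,E_n^\lambda)$ onto $C_n/C_{n-1}$. It is injective by the argument of \ref{5.1}. Now apply Proposition \ref{4.3}(i). In $\cO(Y)\rtimes R$, factoring out commutators with $\cO(Y)$ leaves $\bigoplus_r\cO(Y^r)r$. Since $R$ is abelian, factoring out commutators with $R$ then leaves the invariants of each summand.
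\end{proof}

\textbf{Remark.} For a pair of group type, $\Sigma$ is the convex hull of $W\rho_c$, and $\lambda_E$ is the highest weight of $E$. Each $E^\lambda$ is one dimensional. The layer $A_\lambda(E^\lambda,E^\lambda)$ is then $\cO(\ft)^{W_\lambda}$, by Chevalley's restriction theorem, where $W_\lambda$ is the stabilizer of $\lambda$. So in this case Section 4 is not needed, and \ref{2.1}, \ref{3.3}, \ref{5.1} and \ref{5.2} give a short proof of the reducedness theorem of \cite{LNY} for Lie algebras.

\subsection{}\label{6.2}

Let $\pi=\langle u,v\mid uvu^{-1}=v^{-1}\rangle$ be the fundamental group of the Klein bottle. For a reductive group $\Gamma$, let $\Hom(\pi,\Gamma)$ be the subscheme of $\Gamma\times\Gamma$ defined by this relation. The next result is the counterpart of the theorem of \cite{LNY} for the torus. Its proof uses a quadratic local model, in the manner of Goldman and Millson \cite{GM}.

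\begin{thm}
For every reductive group $\Gamma$, the algebra $\cO(\Hom(\pi,\Gamma))^\Gamma$ is reduced.
\end{thm}

\begin{proof}
The support of a non-zero invariant function is closed and $\Gamma$ stable, so it contains a closed orbit. Thus it suffices to verify the hypothesis of Lemma \ref{5.3} at each point $\phi$ whose orbit is closed. For such $\phi$ the Zariski closure of $\phi(\pi)$ is reductive \cite{R}.

The subgroup $\pi'=\langle u^2,v\rangle$ is free abelian of index two. So $\phi(\pi')$ consists of commuting semisimple elements. Its centralizer $\fz$ in $\operatorname{Lie}\Gamma$ is reductive, and $\phi(u)$ acts on $\fz$ by an automorphism $\theta$ of square $1$. Let $\fz=\kk'\oplus\p'$ be the resulting symmetric pair. Set
$$\iota(y,x)=(\phi(u)\exp y,\ \phi(v)\exp x).$$
For $y\in\kk'\otimes\mathfrak m$ and $x\in\fz\otimes\mathfrak m$, this pair satisfies the relation of $\pi$ exactly when $\theta e^{\ad y}x=-x$. Since $1+e^{\ad y}$ is invertible, this means that $x\in\p'\otimes\mathfrak m$ and $[y,x]=0$. So $\iota$ is an equivariant morphism as in Lemma \ref{5.3}. It remains to conjugate any infinitesimal point $\psi$ at $\phi$ into this form.

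The group $\pi'$ acts on $(\operatorname{Lie}\Gamma)/\fz$ by a sum of non-trivial characters. Hence $H^1(\pi,(\operatorname{Lie}\Gamma)/\fz)=0$. Suppose that $\psi(g)\in\exp(\fz\otimes\mathfrak m)\phi(g)$ modulo $\mathfrak m^j$, for all $g\in\pi$. The failure of this condition modulo $\mathfrak m^{j+1}$ is a $1$-cocycle with values in $((\operatorname{Lie}\Gamma)/\fz)\otimes\mathfrak m^j/\mathfrak m^{j+1}$. It is a coboundary, so it can be removed by conjugation. By induction we may assume that $\psi(g)\in\exp(\fz\otimes\mathfrak m)\phi(g)$ for all $g$.

Finally $\fz=\kk'\oplus(\theta-1)\fz$. So a further conjugation by an element of $\exp(\fz\otimes\mathfrak m)$ brings $\psi(u)$ into $\phi(u)\exp(\kk'\otimes\mathfrak m)$. Then $\psi$ lies in the image of $\iota$.
\end{proof}

\end{document}
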